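# On the number of candidate variables that a random forest needs

Claude

*Autonomous unpublished manuscript*

**Abstract.** At each node, Breiman's random forest looks for the best CART split among $q$ variables drawn at random out of $d$. We determine how large $q$ must be when finitely many variables are relevant and the others are independent noise. For trees whose leaves hold at least $m$ of the $n$ observations, with $m$ anywhere between super-logarithmic size and $n^{1-a}$, we prove under a standard identifiability condition that the forest is consistent if and only if $(q/d)\log^2(n/m)\to\infty$. In the critical window we identify its limit, which is an explicit shrinkage of the regression function. Both results follow from a law of large numbers for the greedy, non-honest algorithm: when relevant variables are rarely offered, the leaf containing a test point has depth $(3/\pi^2+o(1))\log^2(n/m)$. Shape-regular trees have only logarithmic depth, so the irregular cells of CART let it tolerate more noise variables. Finally, we show that without a minimal leaf size, and with bootstrap and Gaussian noise, the critical value of $d/q$ becomes $n^{1+o(1)}$ for polynomially large $q$. The default $q=\sqrt d$ then works, at a suitable depth, in dimension $d=n^\gamma$ for every $\gamma<2$, and fails for $\gamma>2$.

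## 1 Introduction

Let $Y$ be a real response and $X$ a vector of $d$ covariates. A local regression estimator of $g(x)=\mathbb E[Y\mid X=x]$ averages the responses observed in a set that contains $x$. In a CART tree [BFOS84], this set is a box built by successive greedy splits. A random forest [Bre01] averages such trees, each grown on a bootstrap sample, and each allowed to examine only $q$ randomly drawn variables per node. The parameter $q$, often called `mtry`, is what distinguishes forests from bagging. Common choices are $d/3$, $\sqrt d$ and $1+\log_2 d$.

Forests are often used when most covariates are irrelevant. They are known to deteriorate when the relevant ones are offered too rarely [HTF09, Section 15.3.4], but theory says little about where this happens [BS16]. Consistency with CART splits was established in fixed dimension for additive models in [SBV15]. High-dimensional rates under the sufficient impurity decrease (SID) condition were obtained in [CVFL22] when $q/d$ is a fixed fraction, and in [MW24] for single trees. The widest range of $q$ that we know of is that of [KT24], which gives consistency for additive models when $(q/d)\log n\to\infty$. For $q=\sqrt d$, this requires $d=o(\log^2 n)$. All these conditions are only sufficient.

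A necessary and sufficient condition requires understanding the splits made on noise. They determine how fast the sample is used up, and hence how many chances a branch has to meet a relevant variable. Such splits tend to fall near the boundary of the cell. This *end-cut preference* [BFOS84, Section 11.8] harms the pointwise accuracy of CART [CKT22]. Bettinger, Portier and Saumard [BPS25, BPS26] obtain optimal pointwise and uniform rates, in fixed dimension, by imposing two constraints: a minimal leaf size and shape-regular cells. In the opposite direction, Ishwaran [Ish15] argued that end cuts are useful, because they save observations for later splits. The population analysis of noise variables in [SPS26] takes this view to its limit, by assuming that these cuts fall exactly on the boundary and cost nothing.

In this paper we compute what they cost. We keep the minimal leaf size $m$ of [BPS25], drop the shape constraint, and follow the empirical algorithm from the root to a leaf. When relevant variables are rarely offered, the depth of the leaf is $(3/\pi^2+o(1))\log^2(n/m)$ (Theorem 1). The constant depends neither on $q$, nor on the noise distribution, nor on the use of the bootstrap.

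The behavior of the forest is therefore governed by
$$\lambda_n=\frac{3}{\pi^2}\,\frac qd\,\log^2\frac nm .$$
The forest is consistent if and only if $\lambda_n\to\infty$, and it converges to a constant if $\lambda_n\to0$ (Theorem 2). If $\lambda_n\to\lambda$, it converges to a population forest in which each relevant variable is split a Poisson$(\lambda)$ number of times (Theorem 3). To our knowledge, these are the first results giving a necessary and sufficient condition on $q$, or the limit of a greedy forest in the critical regime.

We then remove the constraint on the leaf size. A different mechanism takes over: splits on noise peel off a few observations at a time, and a branch can wait a polynomially long time for a relevant variable. With a suitable depth, consistency holds up to $d/q=n^{1-a}$ for every $a>0$, and the exponent $1$ is optimal (Theorem 4).

Several ingredients come from earlier work. The logarithmic distribution of a single cut on noise appears in [CKT22]. The constant $3/\pi^2$ is the one found by Aldous and Pittel [AP23] for the critical beta-splitting tree [Ald96], in which splits are independent by definition. To locate the maximum of a stationary process, we use a comparison of nested windows due to Samorodnitsky and Shen [SS13]. The main new difficulty is that all the splits of a branch are computed from the same data, and that each variable may be examined several times.

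Section 2 introduces the model and the algorithm. Section 3 gives the depth of the leaves, and Section 4 the phase transition. Section 5 deals with trees that have no minimal leaf size. The proofs follow, and the auxiliary lemmas are collected at the end.

## 2 Mathematical background

### 2.1 Regression set-up

Write $\mu$ for the law of $X$, and $X^S$ for its first $s$ coordinates, which we call *relevant*. The integer $s$ and the law of $(X^S,Y)$ are fixed. The integers $d\ge s$, $q\in\{1,\dots,d\}$ and $m$ may depend on $n$.

**(D)** The pairs $(X,Y),(X_1,Y_1),\dots,(X_n,Y_n)$ are independent and identically distributed.

**(X)** Each coordinate of $X$ is uniform on $[0,1]$. The last $d-s$ coordinates, called *noise coordinates*, are independent of each other and of $(X^S,Y)$. Moreover $d\le n^{K_0}$ for some integer $K_0$.

**(E)** The function $g$ is bounded. Conditionally on $X$, the variable $\varepsilon=Y-g(X)$ is sub-Gaussian with a fixed parameter, and its variance is at least $\sigma_0^2>0$.

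These three assumptions are in force throughout. The dependence among the relevant coordinates is arbitrary, and the noise may be heteroscedastic. Binary responses are covered when the class probabilities stay away from $0$ and $1$.

The risk of an estimator is $\mathcal R(\hat g)=\mathbb E(\hat g(X)-g(X))^2$, and consistency means that it tends to zero. We abbreviate $\operatorname{Var}(g(X)\mid X\in A)$ as $\operatorname{Var}(g\mid A)$, and likewise for means.

### 2.2 The local map of a random forest

Each tree receives weights $w_1,\dots,w_n$, independent of the data. They are either bootstrap multiplicities or all equal to one. For a box $A$, put
$$W(A)=\sum_i w_i\mathbf 1_A(X_i),\qquad \bar Y(A)=\frac1{W(A)}\sum_i w_iY_i\mathbf 1_A(X_i).$$
A split $(j,u)$ divides $A$ into $A^-=A\cap\{x_j\le u\}$ and $A^+=A\setminus A^-$. It is *admissible* if $W(A^\pm)\ge m$. Its CART gain is
$$\Gamma(A,j,u)=\Big(\sum_{X_i\in A^-}w_i\,(Y_i-\bar Y(A))\Big)^2\Big(\frac1{W(A^-)}+\frac1{W(A^+)}\Big).$$

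Starting from $[0,1]^d$, each node draws a uniform set of $q$ coordinates and performs the admissible split of largest gain along them. Ties go to the smallest coordinate, then to the leftmost split. The threshold is placed midway between consecutive values of the observations of the cell that have positive weight. A node whose candidates offer no admissible split is a leaf.

The tree predicts $\bar Y(\mathcal V(x))$, where $\mathcal V(x)$ is the leaf containing $x$. The forest $\hat g$ is the average of $M$ independently randomized trees, with $1\le M\le\infty$. The same observations choose the splits and compute the predictions.

Until Section 5, the leaf size satisfies the following condition.

**(M)** $\log m/\log\log n\to\infty$, and $m\le n^{1-a}$ for some $a>0$.

This includes every polynomial choice of $m$. We write $L=\log(n/m)$, so that $\lambda_n=3qL^2/(\pi^2d)$.

## 3 The depth of the leaves

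Let $A_0\supset A_1\supset\cdots$ be the successive cells that contain the test point $X$ in one tree. Let $N_n$ be the depth of its leaf, and set $A_t=\mathcal V(X)$ for $t\ge N_n$. We measure the size of a cell by
$$\ell_t=\log\big(n\mu(A_t)/m\big),\qquad\text{so that }\ell_0=L.$$

**Theorem 1.** *Suppose that (M) holds.*

*(i) If $(\lambda_n)$ is bounded, then, in probability,*
$$\frac{N_n}{L^2}\to\frac3{\pi^2}\qquad\text{and}\qquad \frac1{L^2}\sup_{t\ge0}\Big|\ell_t^2-\Big(L^2-\frac{\pi^2t}3\Big)_+\Big|\to0 .$$

*(ii) If $\lambda_n\to\infty$, then $\ell_{\lceil Kd/q\rceil}/L\to1$ in probability, for every fixed $K>0$.*

The constant has a simple explanation. In a cell of size $\ell$, the relative position $u$ of a cut on noise has a logit that is nearly uniform on $[-\ell,\ell]$. The test point falls on the two sides with probabilities $u$ and $1-u$. So $\ell$ decreases on average by
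$$\frac1{2\ell}\int_0^1\frac{-u\log u-(1-u)\log(1-u)}{u(1-u)}\,du=\frac{\pi^2}{6\ell},$$
and $\ell^2$ decreases by $\pi^2/3$ per step.

This decrease is due to the balanced cuts, which have probability of order $1/\ell$. The proof must therefore estimate this small probability with a relative error $o(1)$, conditionally on the earlier splits.

## 4 The phase transition

### 4.1 A necessary and sufficient condition for consistency

With $p=\mu(A^-)/\mu(A)$, the population gain of a split is
$$\Delta(A,j,u)=p(1-p)\big(\mathbb E[g\mid A^-]-\mathbb E[g\mid A^+]\big)^2,$$
and $\Delta=0$ if $p\in\{0,1\}$. It vanishes along noise coordinates. For the positive results, the signal must be visible to a greedy rule.

**(G)** For every $\epsilon>0$ there is $\delta>0$ such that every box $B\subset[0,1]^s$ of positive mass with $\operatorname{Var}(g\mid B)\ge\epsilon$ has a split with $\Delta\ge\delta$.

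This is implied by SID, which asks for $\delta$ proportional to $\epsilon$. It also holds for every additive function $g=\sum_jg_j$ with components of bounded variation, by the argument of [KT24]. Indeed, writing each $g_j$ as an integral of steps gives
$$\operatorname{Var}(g\mid B)=\sum_j\operatorname{Cov}(g_j,g\mid B)\le\tfrac12\sum_j\mathrm{TV}(g_j)\,\sup_u\Delta(B,j,u)^{1/2}.$$

**Theorem 2.** *Suppose that (M) holds, and let the number of trees be arbitrary.*

*(i) If $\lambda_n\to\lambda<\infty$, then $\liminf\mathcal R(\hat g)\ge e^{-2s\lambda}\operatorname{Var}g(X)$. If $\lambda=0$, then $\mathbb E(\hat g(X)-\mathbb EY)^2\to0$.*

*(ii) If $\lambda_n\to\infty$ and (G) holds, then $\mathcal R(\hat g)\to0$.*

*Consequently, if $g$ satisfies (G) and $\operatorname{Var}g(X)>0$, the forest is consistent if and only if*
$$\frac qd\,\log^2\frac nm\to\infty .$$

Part (i) needs no structural assumption on $g$. It also rules out consistency in sup-norm.

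### 4.2 The limit in the critical window

Given $x\in[0,1]^s$ and a word $(j_1,\dots,j_k)$ of relevant coordinates, define a box $B(x;j_1,\dots,j_k)$ as follows. Start from $[0,1]^s$. At step $i$, split the current box along $j_i$ at the threshold that maximizes $\Delta$, and keep the side containing $x$.

**(U)** In this construction, the maximizing threshold is always unique.

Let $\Pi$ be a Poisson variable with mean $s\lambda$, and let $j_1,j_2,\dots$ be uniform on $\{1,\dots,s\}$, all independent. Averaging over these variables, define
$$g_\lambda(x)=\mathbb E\Big[\mathbb E\big[g\mid B(x;j_1,\dots,j_\Pi)\big]\Big].$$

**Theorem 3.** *Under (M) and (U), if $\lambda_n\to\lambda<\infty$ and $M\to\infty$, then $\mathbb E\big(\hat g(X)-g_\lambda(X^S)\big)^2\to0$.*

**Example 1 (linear model).** Let $X$ be uniform on the cube and $g(x)=\sum_{j\le s}\theta_jx_j$, with all $\theta_j\neq0$. Population splits fall at midpoints, so (U) holds. Let $\Pi_\lambda$ be Poisson with mean $\lambda$. The forest multiplies the Haar coefficients of level $k$ of each component by $\mathbb P(\Pi_\lambda>k)$, and
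$$\mathcal R(\hat g)\longrightarrow\|\theta\|_2^2\sum_{k\ge0}4^{-k-2}\,\mathbb P(\Pi_\lambda\le k)^2 .$$

### 4.3 Comparison with shape-regular trees

Suppose that $X$ is uniform and that all cells are required to be $\beta$-shape-regular in the sense of [BPS25]: the longest side is at most $\beta$ times the shortest. For $d\ge2$, each child then holds a fraction at least $\beta^{-2}$ of the volume of its parent. With high probability, the depth is therefore $O(L)$. The same is true if each child must receive a fixed fraction of the observations.

For such trees, the proof of Theorem 2(i) shows that consistency requires $qL/d\to\infty$. In the whole range $L\lesssim d/q\ll L^2$, Breiman's splits are thus consistent under (G), while their balanced or shape-regular versions are not. This proves and quantifies the benefit of end cuts suggested in [Ish15].

## 5 Trees without a minimal leaf size

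We now take $m=1$ and stop the trees at a prescribed depth $D$.

**Theorem 4.** *Let $a\in(0,1)$, and let the number of trees be arbitrary.*

*(i) Suppose that (G) holds, that $\varepsilon$ is Gaussian and independent of $X$, and that the weights are bootstrap weights. If*
$$n^a\le q\le d/2,\qquad d/q\le n^{1-a},\qquad Dq/d\to\infty,\qquad Dq/d=o(\log n),$$
*then $\mathcal R(\hat g)\to0$.*

*(ii) If $d/q\ge n^{1+a}$, then $\liminf\mathcal R(\hat g)\ge\operatorname{Var}g(X)$, whatever the depth and the leaf size.*

In part (i), the products $w_i\varepsilon_i^2$ have tails heavier than exponential. Among $q$ noise coordinates, one places an extreme observation at the edge of the cell, and isolating it beats every balanced cut on noise. The depth may then be a power of $n$, whereas the bounds of [CVFL22, KT24] require $2^D\le n$.

**Corollary 5.** *Let $q=\lceil\sqrt d\,\rceil$, and suppose that (G) holds and $\operatorname{Var}g(X)>0$. Under (M), the forest is consistent if and only if $d=o(\log^4n)$. With $m=1$, bootstrap weights, independent Gaussian noise and $d\asymp n^\gamma$, some choice of depth makes it consistent if $0<\gamma<2$, and none does if $\gamma>2$.*

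The corollary is immediate from Theorems 2 and 4. Our results are asymptotic, and they keep $s$ fixed and the noise coordinates independent. Apart from Theorem 4(ii), they do not cover fully grown trees.

## Mathematical proofs

### Conventions and preliminary remarks

We call the coordinates *columns*, and the observations of positive weight in a cell its *rows*. We write $n^{-\infty}$ for a quantity that is $O(n^{-K})$ for every $K$. An event of probability $1-n^{-\infty}$ is *overwhelming*. The constants $c,C>0$ may change from line to line.

Let $C_0,C_1,\dots$ be the candidate sets met along the path of $X$, continued independently after the leaf. They are i.i.d. and independent of the data, the weights and $X$. To study this path, we may therefore assume that all nodes of depth $t$ use $C_t$.

At each time $t$, order all $d$ columns by their best admissible gain in $A_t$, using the tie-breaking rule and placing last those with no admissible split. The *winner* $J_t$ is the highest element of $C_t$.

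The rest of this subsection assumes (M), so that $L\asymp\log n$. A quantity is *negligible* if it is $O(L^{-K})$ for every $K$. For instance, $L^Cm^{-c}$ is negligible.

**Rounding.** We round every chosen threshold to the grid of mesh $n^{-K_0-10}$. With probability $1-O(n^{-8})$, any two entries of a column differ by more than two meshes. On this event, rounding changes no set of rows, and it changes the path of $X$ with probability at most $n^{-9}$. Off this event, we stop at depth $n$ and use $0/0=0$. Predictions are bounded by $\max_i|Y_i|$, so it suffices to treat the rounded algorithm.

**A good event.** Let $\Omega$ be the event on which the above spacing holds, $\max_i w_i\le\log n$, $\max_i|Y_i|\le\log n$, and
$$\Big|\sum_iw_iY_i^k\mathbf 1_A(X_i)-n\,\mathbb E[Y^k\mathbf 1_A(X)]\Big|\le L^C\big(\sqrt{n\mu(A)}+1\big),\qquad k=0,1,2,\tag{1}$$
for all boxes $A$ defined by at most $L^3$ inequalities. Then $\mathbb P(\Omega^c)=O(n^{-8})$. To see this, condition on the weights and apply Bernstein's inequality to the $\exp(O(L^4))$ such boxes with endpoints on the grid, treating the positive and negative parts of $Y$ separately. Any other box lies between two neighboring grid boxes.

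On $\Omega$, consider such a box with $W(A)\ge m$ or $n\mu(A)\ge m$. The quantities $W(A)/(n\mu(A))-1$ and $\bar Y(A)-\mathbb E[g\mid A]$ are negligible. The numbers $a_i=w_i(Y_i-\bar Y(A))$, indexed by the rows of $A$, satisfy
$$\sum a_i=0,\qquad |a_i|\le2\log^2n,\qquad\sum a_i^2\ge c\,W(A).\tag{2}$$
In particular, $-1\le\ell_t\le L$ for $t\le L^3$. Define
$$\rho_1=\min\{t:\ell_t<L/\log L\},\qquad\rho_2=\min\{t:\ell_t<\log L\}.$$
On $\Omega$, every column has an admissible split at all times $t<\rho_2\wedge L^2$. Each split removes weight at least $m$, so
$$\rho_2\le N_n\le\rho_2+2L\qquad\text{on }\Omega\cap\{\rho_2\le L^2\}.\tag{3}$$

**Losses.** The *loss* at time $t$ is $\delta_t=\ell_t-\ell_{t+1}\geq 0$. Given the data, the weights, the candidate sets and the path up to time $t$, the point $X$ has law $\mu(\cdot\mid A_t)$. If the next split has mass fractions $p$ and $1-p$, then conditionally
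$$\delta_t=-\log p\ \text{ with probability }p,\qquad\delta_t=-\log(1-p)\ \text{ otherwise}.\tag{4}$$
The conditional mean of $\delta_t$ is thus at most $\log2$.

### Proof of Theorem 1

Fix a constant $\Lambda$ and an integer horizon $D$ with
$$1\le D\le L^2,\qquad Dq/d\le\Lambda .$$
Put $\tau=\lceil L^{5/4}\rceil$. A noise column is *rested* at time $t$ if it belongs to no $C_r$ with $t-\tau\le r<t$. Let $F_t$ be the event that $J_t$ is a rested noise column. Let $\mathcal P_t$ be generated by $(w_i,X_i^S,Y_i)_{i\le n}$ and by the path up to time $t$, that is, the first $t$ splits and the sides taken.

We prove three propositions. The first bounds the loss caused by columns that are split repeatedly. The second computes the loss caused by rested columns. The third shows that the remaining columns can be ignored.

**Proposition 6.** *We have*
$$\mathbb E\sum_{t<D\wedge\rho_1}\delta_t\le s\Lambda+DL^{-1+o(1)},\tag{5}$$
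$$\mathbb E\sum_{t<D\wedge\rho_1}\delta_t\,\mathbf 1\{J_t=J_r\text{ for some }r\in[t-\tau,t)\}\le L^{3/4+o(1)}.\tag{6}$$

*Proof.* Set $\beta_k=2^{-k}L/\log L$ for $0\le k\le k_*$, where $k_*$ is the last index with $\beta_k\ge(\log L)^2$. Let $b_k$ be the grid point nearest to $e^{-\beta_k}$. Define the nested zones $\mathcal Z_k=[b_k,1-b_k]$, which shrink as $k$ grows.

A split *touches* $\mathcal Z_k$ if some threshold in $\mathcal Z_k$ divides the rows of the cell in the same way. For a noise column $j$, let $T_k^j$ be the first time $t<\rho_1$ at which $j$ is split with a split touching $\mathcal Z_k$, and $T^j_k=\infty$ if there is none. Thus $T_0^j\le T_1^j\le\cdots$. Put
$$R_k(t)=\sum_j\mathbb P(T_k^j<t),\qquad\text{and note that }R_k(t)\le t.$$

*Step 1: hiding the middle of a column.* Fix $j$ and $l$. The *restricted run* is the algorithm in which splits of $j$ that touch $\mathcal Z_l$ are forbidden. We stop it when the size of its cell falls below $\beta_0$. It has the same cells as the true run up to time $T^j_l\wedge\rho_1$.

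Let $\mathcal G$ be generated by all the randomness except the values of the entries of column $j$ that lie in $\mathcal Z_l$. The indices of these entries are included in $\mathcal G$. An allowed split of $j$ lies between two consecutive entries on the same side of $\mathcal Z_l$. Hence the restricted run is $\mathcal G$-measurable. Given $\mathcal G$, the hidden entries are i.i.d. uniform on $\mathcal Z_l$.

Let $A$ be the cell of the restricted run at a time $t<D$ at which it has not stopped and $j\in C_t$. Let $v$ be the best allowed gain, with $v=-\infty$ if there is none. Define two events:

- $H_k$: the best admissible forbidden split touches $\mathcal Z_k$ and has gain at least $v$;
- $H'$: some admissible forbidden split has gain larger than $v$.

We claim that, for $k\ge l+3$,
$$\mathbb P(H_k\cap\Omega\mid\mathcal G)\le C2^{l-k}\,\mathbb P(H'\mid\mathcal G)+n^{-\infty}.\tag{7}$$
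We may assume that the $j$-th side of $A$ contains the interior of $\mathcal Z_l$, since otherwise no split is forbidden. The two parts of $A$ outside $\mathcal Z_l$ have relative mass at most $2b_l$. They have the same population mean as $A$, because $j$ is a noise column. By (1), on $\Omega$, each of them has
$$\text{weight at most }L^Cb_lW(A)\qquad\text{and}\qquad\Big|\sum a_i\Big|\le L^C\sqrt{b_lW(A)}.$$
These bounds, the bound $W(A)\ge me^{\beta_0}/2$ and (2) are $\mathcal G$-measurable conditions, so we may assume that they hold.

Apply Lemma 12 to the hidden rows, with $u$ the relative position in $\mathcal Z_l$ and $z$ its logit. On the window $|z|\le\beta_l/2$ we have $u(1-u)\ge ce^{-\beta_l/2}$. The visible rows therefore change the normalized sums by at most $L^Ce^{-\beta_l/4}$, which is negligible. So, with overwhelming probability, all splits in this window are admissible, and a fixed multiple of $\sqrt\Gamma$ is within a negligible distance of $|U(z)|$.

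On $H_k$, the maximum over the window is at least $v$ and is attained at some $|z|\le\beta_k+1$. Summing Lemma 11(b) over $O(\beta_k)$ unit intervals proves (7). In particular, $\mathbb P(H_k\cap\Omega\mid\mathcal G)\le C2^{l-k}$ for every $k\ge l$.

*Step 2: a recursion.* On $\{T_k^j=t\}$, let $l\le k$ be the smallest index with $T_l^j=t$. The restricted run for $(j,l)$ then has the true cell at time $t$, and $H_k$ occurs.

Suppose that $l\ge1$. The restricted run has then touched $\mathcal Z_{l-1}$ along $j$ before time $t$. This event is independent of $C_t$ and implies $T^j_{l-1}<t$. On $\Omega$, this case thus has probability at most
$$C2^{l-k}\,\frac qd\,\mathbb P(T_{l-1}^j<t).$$

Suppose that $l=0$ and $k\ge3$. If $j\in C_t$ and $H'$ occurs, then $T_0^j\le t$. The expected number of such times $t<D$ is therefore at most $(1+\Lambda)\mathbb P(T_0^j<D)$. By (7), this case contributes at most $C2^{-k}D$ after summation over $t$ and $j$. The same bound is trivial for $k<3$.

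The event $\Omega^c$ adds at most $D\,\mathbb P(\Omega^c)$ to $R_k(t)$. Hence, for $t\le D$,
$$2^kR_k(t)\le CD+C\,\frac qd\sum_{r<t}\sum_{l<k}2^lR_l(r).$$
Iterating gives
$$2^kR_k(D)\le CD\sum_{i\ge0}\Big(\frac{Cq}d\Big)^i\binom Di\binom ki\le CD\sum_{i\ge0}\frac{(C\Lambda k)^i}{i!^2}\le CD\,e^{2\sqrt{C\Lambda k}}.$$
Since $k=O(\log L)$, we obtain
$$R_k(D)\le D\beta_kL^{-1+o(1)}.\tag{8}$$

*Step 3: proof of (5).* Consider a split of $j$ before time $T_{k_*}^j$, in a cell whose $j$-th side still contains the interior of $\mathcal Z_{k_*}$. It cuts off a fraction at most $2b_{k_*}$ of the mass. By (4), its mean loss is negligible. The probability that $X$ ever falls in the small part of such a split is negligible too, and the total loss is at most $L+1$ on $\Omega$.

Up to a negligible term, it remains to count the splits on relevant columns, and the splits of each $j$ at times $t\ge T_{k_*}^j$. Each has conditional mean loss at most $\log 2$. Their expected numbers are at most $s\Lambda$ and $(1+\Lambda)R_{k_*}(D)$. With (8), this proves (5).

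*Step 4: proof of (6).* By the same argument, it suffices to count the pairs $(j,t)$ with $J_t=j$, $T_{k_*}^j\le t<D$, and $J_r=j$ for some $r\in[t-\tau,t)$. Choose $l$ with $\beta_l\in[\sqrt L,2\sqrt L)$.

Suppose first that $T_l^j<t$. Then $j\in C_t$, and $j\in C_r$ for some $r\in[t-\tau,t)$ with $r\ge T_l^j$. The candidate sets after time $T_l^j$ are independent of the past. The expected number of these pairs is thus at most
$$R_l(D)\Big(\frac{\tau q}d+D\tau\frac{q^2}{d^2}\Big)\le\tau L^{-1/2+o(1)}.$$

Otherwise $T_l^j=T_{k_*}^j=t$, and the restricted run for $(j,l)$ split $j$ at time $r$. If that run splits $j$ at time $r$, then either $J_r=j$, or $T_l^j<r$ and $j\in C_r$. For each $r$, the probabilities of these events sum over $j$ to at most $1+\Lambda$. By Step 1, the expected number of pairs of this second kind is at most
$$D\tau\,(1+\Lambda)\,\frac qd\,C2^{l-k_*}\le\tau L^{-1/2+o(1)}.\qquad\square$$

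Let $\Theta_t$ be the event that $t\le\tau$ or $\ell_{t-\tau}-\ell_t\ge(\log L)^2$.

**Proposition 7.** *Let $\varphi(x)$ be one of $x\wedge1$, $x$, $x^2$, $x^4$, and put $c_\varphi=2\int_0^1\varphi(-\log u)(1-u)^{-1}du$. With probability tending to one, for all $t<D\wedge\rho_2$ such that $\Theta_t$ holds,*
$$2\ell_t\,\mathbb E[\varphi(\delta_t)\mathbf 1_{F_t}\mid\mathcal P_t]=c_\varphi\,\mathbb P(F_t\mid\mathcal P_t)+o(1),$$
*where the $o(1)$ is bounded by a deterministic sequence that does not depend on $t$. For $\varphi(x)=x$, we have $c_\varphi=\pi^2/3$.*

*Proof.* Fix $t$ and put $r=(t-\tau)_+$. Let $O$ be the set of rested columns in $C_t$. Let $\mathcal H_0$ be generated by the weights, the responses, $C_0,\dots,C_t$ and all the columns outside $O$. Let $\mathcal H$ contain in addition the path up to time $r$ and the set of rows of $A_r$.

Let $\Xi$ be the array of entries in these rows and in the columns $O$. Let $\nu$ be the product law under which each entry is uniform on the corresponding side of $A_r$.

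*Step 1: the path carries little information.* Fix a possible path $\pi$ of length $r$, ending in a box $A$. Given $\mathcal H_0$ and the set of rows of $A$, the entries in these rows and in the columns $O$ are independent and uniform on the sides of $A$. Let $p_\pi$ be the conditional probability that the path equals $\pi$. Conditioning further on this event produces a law whose relative entropy is at most $\log(1/p_\pi)$.

There are $\exp(O(L^3))$ possible paths, and $\sum_\pi\mathbb Ep_\pi=1$. Jensen's inequality gives
$$\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(\Xi\mid\mathcal H)\,\|\,\nu\big)\le\sum_\pi\mathbb E[p_\pi\log(1/p_\pi)]\le CL^3.$$
For $r=0$, this entropy is zero.

*Step 2: the information is shared among the descendants.* Between times $r$ and $t$, no column of $O$ is examined. The partition of $A_r$ into its descendants $A'$ of depth $t$, and their sets of rows, are therefore $\mathcal H$-measurable. Given $\mathcal H$, the test point selects $A'$ with probability $\mu(A')/\mu(A_r)$, independently of $\Xi$.

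Relative entropy with respect to a product law is superadditive. So the entropies of the subarrays attached to the different $A'$ sum to at most the entropy of $\Xi$.

Let $\mathcal H_t$ be generated by $\mathcal H$ and the path up to time $t$, so that $\mathcal P_t\subset\mathcal H_t$. Let $\mathrm{KL}_t$ be the relative entropy, given $\mathcal H_t$, of the subarray attached to $A_t$. We have shown that
$$\mathbb E[\mathrm{KL}_t\,\mathbf 1_{\Theta_t}]\le CL^3e^{-(\log L)^2}.$$
By Pinsker's inequality, $\mathbb E[\mathrm{TV}_t\,\mathbf 1_{\Theta_t}]$ is negligible, where $\mathrm{TV}_t$ is the corresponding total variation distance.

*Step 3: the next split.* The best gain among the columns of $C_t\setminus O$ is $\mathcal H_t$-measurable, so it acts as a fixed level $v$. If $O$ is empty, then $F_t$ is impossible and there is nothing to prove.

Suppose for the moment that the subarray has exactly the product law, that $\ell_t\ge\log L$, and that the weights and responses in $A_t$ obey the bounds valid on $\Omega$. Apply Lemma 12 independently to the columns of $O$, which share the same constant $\kappa$. Let $G(z)$ be the largest value of $\sqrt{W(A_t)\Gamma}/\kappa$ among the admissible splits of these columns whose relative position has logit $z$. Then $G$ satisfies the assumptions of Lemma 11 with $\ell=\ell_t-1$.

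By (4), a split at logit $z$ gives $\varphi(\delta_t)$ the conditional mean
$$\psi(z)=u\,\varphi(-\log u)+(1-u)\,\varphi(-\log(1-u)),\qquad u=\frac{e^z}{1+e^z},$$
up to a negligible rounding error. The function $\psi$ is continuous, is at most $Ce^{-|z|/2}$, and has integral $c_\varphi$. We use Lemma 11(a) on a large compact interval, Lemma 11(b) on the rest of $[-\ell/2,\ell/2]$, and the bound on $\psi$ beyond. This gives the announced identity conditionally on $\mathcal H_t$.

In general, the error is at most $CL$ times the sum of $\mathrm{TV}_t$ and the indicator that the bounds on $A_t$ fail. Its expectation on $\Theta_t$ is negligible. We conclude by conditioning on $\mathcal P_t$, applying Markov's inequality and taking a union bound over $t<D$. $\square$

**Proposition 8.** *If $d/q\ge L^{3/2}$, then $\max_{t<D}\mathbb P(F_t^c\mid\mathcal P_t)\to0$ in probability, and*
$$\mathbb E\sum_{t<D\wedge\rho_1}\delta_t\mathbf 1_{F_t^c}=o(L).$$

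*Proof.* Let $\mathcal J_t$ be generated by the data, the weights, $X$ and $J_0,\dots,J_{t-1}$. It contains $\mathcal P_t$. Let $h_t$ be the number of columns ranked below $J_t$ at time $t$. Put $y_t=(q-1)/h_t$, with $y_t=0$ if $q=1$.

Prescribing the sequence of winners imposes a separate condition on each candidate set. Thus, given $\mathcal J_t$ and for $r<t$, the set $C_r\setminus\{J_r\}$ is uniform among the $(q-1)$-subsets of the $h_r$ columns below $J_r$. Any given column other than $J_r$ belongs to $C_r$ with conditional probability at most $y_r$.

The variables $h_t$ are i.i.d., with $\mathbb P(h_t=h)=\binom h{q-1}/\binom dq$. For $q\ge2$ and fixed $\epsilon\in(0,1)$, it follows that
$$\mathbb Ey_t=\sum_{h=q-1}^{d-1}\binom{h-1}{q-2}\Big/\binom dq=\frac qd,\qquad\mathbb P(y_t>\epsilon)\le\Big(\frac q{\epsilon d}\Big)^2 .$$
The second bound holds because $y_t>\epsilon$ forces all the candidates to be among the $q/\epsilon$ lowest columns. Since $y_t\le 1$, we get $\mathbb Ey_t^2=o(q/d)$.

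As $\tau q/d\to0$, a sum of $2\tau$ consecutive variables $y_r$ has second moment $o(\tau q/d)$. Markov's inequality and a union bound over at most $D/\tau+1$ such sums show that
$$Q:=1\wedge\max_{t<D}\sum_{t-\tau\le r<t}y_r$$
satisfies $\mathbb EQ\to0$.

The event $F_t^c$ means that $J_t$ is relevant, or is one of the last $\tau$ winners, or was a losing candidate during the last $\tau$ steps. Therefore
$$\mathbb P(F_t^c\mid\mathcal P_t)\le(s+\tau)\,q/d+\mathbb E[Q\mid\mathcal P_t],$$
and Doob's maximal inequality gives the first claim.

For the second claim, the first two cases contribute $o(L)$, by (4) and (6). For the third case, we condition on $\mathcal J_D$, which determines the losses. Its contribution is at most $(L+1)\mathbb EQ+o(1)$. $\square$

**End of the proof.** Assume first that $d/q\ge L^{3/2}$. Put $f_t=\mathbb P(F_t\mid\mathcal P_{t+1})$. By Propositions 7 and 8, with probability tending to one,
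$$2\ell_t\,\mathbb E[\varphi(\delta_t)f_t\mid\mathcal P_t]=c_\varphi+o(1)\tag{9}$$
for the four functions $\varphi$ and all $t<D\wedge\rho_2$ at which $\Theta_t$ holds. Let $\rho$ be the first time at which $t=D\wedge\rho_2$, or $\Theta_t$ fails, or (9) fails. It is a stopping time.

For $t<\rho$, (9) gives $\mathbb E[e^{-(\delta_t\wedge1)}\mid\mathcal P_t]\le1-c/L$. Hence
$$\mathbb P(\rho\ge t,\ \Theta_t^c)\le\exp\big((\log L)^2-c\tau/L\big),$$
which is negligible. So $\rho=D\wedge\rho_2$ with probability tending to one.

Let $\xi_t=\ell_t^2-\ell_{t+1}^2=2\ell_t\delta_t-\delta_t^2$. For $t<\rho$, we have $\ell_t\ge\log L$, and (9) yields
$$\mathbb E[\xi_tf_t\mid\mathcal P_t]=\pi^2/3+o(1),\qquad\mathbb E[(\xi_tf_t)^2\mid\mathcal P_t]\le CL .$$
The associated martingale has variance $O(L^3)$. By Doob's inequality,
$$\max_{t\le D\wedge\rho_2}\Big|\sum_{r<t}\xi_rf_r-\frac{\pi^2t}3\Big|=o_{\mathbb P}(L^2).$$
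On $\Omega$, we have $0\le\xi_t\le2L\delta_t$ for $t<D\wedge\rho_2$. Since the $\xi_t$ sum to at most $L^2$, the first inequality gives
$$D\wedge\rho_2\le(3/\pi^2+o_{\mathbb P}(1))L^2.\tag{10}$$
By Proposition 8, $\mathbb E\sum_{t<D\wedge\rho_1}\delta_t(1-f_t)=o(L)$. The second inequality then gives
$$\max_{t\le D\wedge\rho_1}\big|L^2-\ell_t^2-\pi^2t/3\big|=o_{\mathbb P}(L^2).\tag{11}$$

For (i), take $D=\lfloor L^2\rfloor$, which is allowed because $(\lambda_n)$ is bounded. By (10), $\rho_1\le\rho_2<D$ with probability tending to one. Evaluating (11) at $t=\rho_1$ gives $\rho_1=(3/\pi^2+o_{\mathbb P}(1))L^2$. Together with (3) and (10), this proves the first limit. The second follows from (11), since $\ell_t^2=o(L^2)$ after $\rho_1$.

For (ii), take $D=\lceil Kd/q\rceil=o(L^2)$. Along the indices with $d/q\ge L^{3/2}$, use (11). Along the others, use (5) and Markov's inequality. In both cases $\ell_{D\wedge\rho_1}/L\to1$ in probability, which also forces $\rho_1>D$ with probability tending to one. $\square$

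### Proof of Theorem 2

Let $\hat g_1$ be one tree, and put $\bar g(x)=\mathbb E[g\mid\mathcal V(x)]$. By Lemma 13, $\mathbb E(\hat g_1(X)-\bar g(X))^2\to0$.

(i) By Theorem 1(i), the probability that no relevant column is offered along the path is at least $e^{-s\lambda}-o(1)$. On this event, $\bar g(X)=\mathbb EY$ and $\operatorname{Var}(g\mid\mathcal V(X))=\operatorname{Var}g(X)$. With Jensen's inequality, this proves the claim for $\lambda=0$. In general, by linearity in the trees,
$$\mathbb E\big[(g(X)-\hat g(X))(g(X)-\mathbb EY)\big]=\mathbb E\operatorname{Var}(g\mid\mathcal V(X))+o(1)\ge e^{-s\lambda}\operatorname{Var}g(X)-o(1).$$
The Cauchy–Schwarz inequality gives the lower bound.

(ii) On $\Omega$, a cell $A_t$ with $t\le L^2$ and $\ell_t\ge\log L$ is $L^{-1/2}$-faithful, in the sense defined before Lemma 14. Indeed, by (1), the children of an admissible split have empirical proportions and means within a negligible distance of the population ones. Moreover, a split with $\Delta>L^{-1/2}$ has $n\mu(A^\pm)\ge cm\sqrt L$, so it is admissible.

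By Theorem 1(ii), the cells of depth less than $D=\lceil Kd/q\rceil$ are all faithful, with probability tending to one. Apply Lemma 14, and let $n\to\infty$, then $K\to\infty$, then $\epsilon\to0$. We get $\mathbb E\operatorname{Var}(g\mid\mathcal V(X))\to0$. Thus $\mathcal R(\hat g_1)\to0$, and $\mathcal R(\hat g)\le\mathcal R(\hat g_1)$ by Jensen's inequality.

Finally, if $\lambda_n\not\to\infty$, the proof of (i) applies along a convergent subsequence. $\square$

### Proof of Theorem 3

Put $D_*=\lfloor3L^2/\pi^2\rfloor$. Each set $C_t$ contains exactly one relevant column with probability $(1+o(1))sq/d$, and several with probability $O(q^2/d^2)$. Let $\omega_n$ be the word formed by the relevant columns of $C_0,\dots,C_{D_*-1}$, in order of appearance. It converges in total variation to $(j_1,\dots,j_\Pi)$.

Fix $\epsilon>0$. Outside an event of probability $O(\epsilon)+o(1)$, no relevant column is offered between times $(1-\epsilon)D_*$ and $(1+\epsilon)D_*$. By Theorem 1, with probability tending to one, the leaf is reached before the second of these times and the cells are $L^{-1/2}$-faithful until the first.

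The map $(B,u)\mapsto\Delta(B,j,u)$ is continuous at boxes of positive mass, because the marginals are uniform and $\Delta\le4\|g\|_\infty^2p(1-p)$. Under (U), its maximum in $u$ is positive and attained at a single point, for every box of the population construction.

Suppose that the projection of a faithful cell on the relevant coordinates is close to such a box, and that $j$ is the only relevant candidate. Then $j$ wins, and its threshold is close to the population threshold. Splits on noise columns leave the projection unchanged. The length of $\omega_n$ is tight, so an induction on this length gives
$$\bar g(X)-\mathbb E[g\mid B(X^S;\omega_n)]\to0$$
in probability. The convergence also holds in $L^2$, since $g$ is bounded. By Lemma 13, we may replace $\bar g$ by $\hat g_1$.

Now take the conditional expectation given the data and $X$. The first term becomes the infinite forest. The word $\omega_n$ is independent of the data and of $X$, so the second term converges to $g_\lambda(X^S)$. Using $M$ trees adds a mean squared error $O(1/M)$. $\square$

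### Proof of Theorem 4

No rounding is used in this proof.

(i) Put $\Lambda_n=Dq/d$, $b=a/4$ and $h=\lceil\log^6n\rceil$. Note that $D\le n^{1-a}\log n$. Let $B_t$ be the projection of $A_t$ on the relevant coordinates, and write $\mu(B)=\mathbb P(X^S\in B)$. The path is *tame* at time $t$ if $\mu(B_t)\ge n^{-b}$ and each earlier split on a noise column removed at most $h$ rows from the cell of $X$.

*Step 1: tame cells.* Consider any set of $N$ rows obtained from the rows with $X_i^S\in B$, where $B$ is a box with $\mu(B)\ge n^{-b}$, by deleting at most $Dh$ of them. With overwhelming probability, all such sets have the following properties.

- The sums of $1$, $w_i$, $w_iY_i$, $w_iY_i^2$ and $w_i^2(1+Y_i^2)$ over any sub-box of $B$ are within $o(n\mu(B))$ of their expectations before deletion. Moreover, $w_i$ and $|Y_i|$ are at most $\log n$. In particular $N\asymp n\mu(B)$, $\bar Y=\mathbb E[g\mid B]+o(1)$ and $\sum a_i^2\le CN$, where $a_i=w_i(Y_i-\bar Y)$.
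- At least $Nn^{-o(1)}$ rows are *outliers*, meaning that $w_i\ge(\log n)^{3/4}$ and $|Y_i|\ge(\log n)^{3/8}$.

To check this, replace the weights by independent Poisson$(1)$ variables. Conditioning on their sum multiplies probabilities by $O(\sqrt n)$ only. Given $X_i$, an observation is then an outlier with probability at least $\exp(-C(\log n)^{3/4}\log\log n)$. Hoeffding's inequality, after truncation and over a polynomial net of boxes, bounds all the deviations by $n^{1/2+o(1)}$. The deletions change the sums by at most $n^{1-a+o(1)}$. Both errors are polynomially smaller than $n^{1-b}$.

*Step 2: a large gain is always available.* Let $t<D$. The expected number of noise columns that lie in $C_t$ and in no earlier candidate set is
$$(d-s)\,\frac qd\Big(1-\frac qd\Big)^t\ge\frac q2\,e^{-2\Lambda_n}\ge n^{a-o(1)}.$$
The corresponding indicators are negatively associated [JP83], so Chernoff's bound applies. Their sum is at least half its mean, with overwhelming probability.

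These columns are independent of each other and of the path up to time $t$. In each of them, the smallest entry in $A_t$ belongs to a uniformly distributed row. At a tame time, one of these rows is therefore an outlier, with overwhelming probability. Isolating it has gain at least
$$w_i(Y_i-\bar Y)^2\ge\tfrac12(\log n)^{3/2}.$$

*Step 3: wide cuts on noise have smaller gains.* Since $\Lambda_n=o(\log n)$, with overwhelming probability no column is offered more than $\log n$ times. Fix a noise column $j$. Condition on the weights, the responses, the candidate sets, the other columns and the other coordinates of $X$.

A *script* prescribes what happens each time that $j$ is offered. Either $j$ is ignored, or the $k$ lowest or the $k$ highest rows along $j$ are removed, for a specified $k\le h$. There are at most
$$(2h+1)^{\log n}=\exp(O(\log n\,\log\log n))$$
scripts, and a tame path follows one of them.

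Run the algorithm with a fixed script. By the Markov property of order statistics, the entries of column $j$ in the current cell are, conditionally on the run so far, i.i.d. uniform on the interval delimited by the entries that the script has removed. In particular, their order is a uniform permutation.

Put $y=(\log n)^{9/8}$, and suppose that the current rows have the properties of Step 1. By Bernstein's inequality for sampling without replacement [Hoe63], the sum of the $a_i$ over the $k$ lowest rows is at most $C(\sqrt{ky}+y\log^2n)$ in absolute value, except with probability $2e^{-y}$. The same holds for the $k$ highest rows. Every split with more than $h$ rows on each side then has gain at most $Cy$.

Moreover, except with probability $e^{-ch}$, the $h+1$ extreme entries at each end lie within a fraction $4h/N$ of that end of the interval. A slab with at most $h$ rows then has relative mass at most $5h/N$.

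A union bound over scripts, columns, times and $k$ shows that both conclusions hold at all tame times, with overwhelming probability.

*Step 4: conclusion.* By Steps 2 and 3, a split on noise at a tame time cuts off at most $h$ rows. The probability that $X$ ever enters one of these slabs is at most $CDh\,n^{b-1}\le n^{b-a+o(1)}$.

A split on a relevant column at most doubles $1/\mu(B_t)$ in conditional mean. Hence
$$\mathbb E[1/\mu(B_D)]\le(1+sq/d)^D=n^{o(1)}.$$
By Markov's inequality, the path is tame up to time $D$ with probability $1-n^{-b+o(1)}$. Step 1 and the bound $|\hat g_1|\le\max_i|Y_i|$ now give $\mathbb E(\hat g_1(X)-\mathbb E[g\mid A_D])^2\to0$.

It remains to check that tame cells are $o(1)$-faithful. On noise columns, all gains are at most a power of $\log n$, so $\Gamma/W\to0$. On relevant columns, Step 1 handles the splits whose mass fractions stay away from zero. If the smaller child has mass fraction $p$, then $\Delta\le Cp$, and the Cauchy–Schwarz inequality gives $\Gamma/W\le Cp+o(1)$. This handles the remaining splits. Lemma 14 and Jensen's inequality complete the proof of (i).

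(ii) Let $X'$ be obtained from $X$ by resampling $X^S$. The depth is at most $n$, so a tree separates $X$ from $X'$ with probability at most $snq/d\le sn^{-a}$, conditionally on the data. Hence
$$\mathbb E(\hat g(X)-\hat g(X'))^2\le4sn^{-a}\,\mathbb E\max_iY_i^2\to0 .$$
So $\hat g$ is within $o(1)$, in $L^2$, of its average over the relevant coordinates. This average is orthogonal to $g(X)-\mathbb EY$, which gives the result. $\square$

## 6 Auxiliary results and technical lemmas

Let $U_1,\dots,U_k$ be independent, centered, continuous Gaussian processes on $\mathbb R$ with covariance $e^{-|z-z'|/2}$, that is, stationary Ornstein–Uhlenbeck processes. For a bounded set $I$, put
$$V(I)=\max_{j\le k}\,\sup_{z\in I}|U_j(z)|.$$
Write $V_\ell=V([-\ell,\ell])$, and let $\zeta_\ell$ be the point where this maximum is attained. Below, $v\in[-\infty,\infty)$ is arbitrary. Lemmas 9 and 11–13 are stated under (M).

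**Lemma 9.** *Let $I$ be an interval of fixed length, and $O$ a bounded set at distance at least $\epsilon$ from $I$, with $\epsilon>0$ fixed. Then $V(I)\ne V(O)$ almost surely, so $\zeta_\ell$ is almost surely unique. If $k\le n^{K_0}$ and $\eta>0$ is negligible, then, uniformly in $k$, $v$, $O$ and the position of $I$,*
$$\mathbb P\big(V(I)\ge (V(O)\vee v)-\eta\big)\le(1+o(1))\,\mathbb P\big(V(I)>(V(O)\vee v)+\eta\big)+n^{-\infty}.$$

*Proof.* Let $\chi$ be the piecewise linear function equal to $1$ on $I$ and to $0$ at distance at least $\epsilon$ from $I$. It belongs to the Cameron–Martin space, which is $H^1(\mathbb R)$. So $U_j=\gamma_j\chi+U_j'$, where $\gamma_j$ is a centered Gaussian variable independent of $U_j'$, whose positive variance depends only on $|I|$ and $\epsilon$.

Conditioning on everything but one $\gamma_j$ shows three things: $V(I)$ has no atom, $V(I)\ne V(O)$ almost surely, and $V(I)$ is attained by a single index and a single sign.

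Consider the part of the left-hand event on which $V(I)=\sup_IU_j$. Adding $3\eta$ to $\gamma_j$ maps it into the corresponding part of the right-hand event. On $\{|\gamma_j|\le\log n\}$, this shift changes the density by a factor $1+o(1)$. For the negative sign, subtract $3\eta$ instead. Summing over the indices and signs gives the result. $\square$

The next lemma says that the location of the maximum is locally uniform, and nearly independent of its value. The comparison (12) is the idea of [SS13]. We need, in addition, uniformity in $k$ and $v$.

**Lemma 10.** *Put $P_\ell(I)=\mathbb P(\zeta_\ell\in I,\ V_\ell>v)$. As $\ell\to\infty$, uniformly in $k\ge1$ and $v$:*

*(a) $2\ell\,P_\ell(I)=|I|\,\mathbb P(V_\ell>v)+o(1)$ for each fixed bounded interval $I$;*

*(b) for fixed $\epsilon>0$, $P_\ell(I)\le C_\epsilon\ell^{-1}\,\mathbb P(V_\ell>v)$ for all intervals $I\subset[-(1-2\epsilon)\ell,(1-2\epsilon)\ell]$ of length at most $3$.*

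*Proof.* A maximizer over a window is also the maximizer over any smaller window that contains it. By stationarity, for $I\subset[-(1-2\epsilon)\ell,(1-2\epsilon)\ell]$ and $|x|\le\epsilon\ell$,
$$P_{(1+\epsilon)\ell}(I+x)\le P_\ell(I)\le P_{(1-\epsilon)\ell}(I+x).\tag{12}$$
Summing the right-hand inequality over disjoint translates proves (b).

Next, divide $[-\ell,\ell]$ into a fixed number $K$ of equal blocks, separated by $K-1$ gaps of length $\sqrt\ell$. By (b), $\zeta_\ell$ lies in a gap with probability $o(1)$.

The process $(U_1,\dots,U_k)$ is a reversible Markov process whose spectral gap is $1/2$ for every $k$. Two events separated by a gap thus have covariance at most $e^{-\sqrt\ell/2}$ in absolute value. The block maxima have a common continuous distribution function $\Phi$. Their images under $\Phi$ therefore converge in law to independent uniform variables, uniformly in $k$.

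It follows that each block has $P_\ell$-measure $(1-\Phi(v)^K)/K+o(1)$, which equals $\mathbb P(V_\ell>v)/K+o(1)$. Since $K$ is arbitrary, for each fixed $\alpha\in(0,1)$,
$$P_\ell([-\alpha\ell,\alpha\ell])=\alpha\,\mathbb P(V_\ell>v)+o(1).$$

To prove (a), we may take $I$ half-open. Sum (12) over $x\in|I|\mathbb Z\cap[-\epsilon\ell,\epsilon\ell]$, and use that $V_\ell$ increases with $\ell$. This gives
$$\frac{\mathbb P(V_\ell>v)}{1+\epsilon}-o(1)\le\frac{2\ell}{|I|}\,P_\ell(I)\le\frac{\mathbb P(V_\ell>v)}{1-\epsilon}+o(1).$$
Let $\epsilon\to0$. $\square$

**Lemma 11.** *Let $k\le n^{K_0}$ and $\frac12\log L\le\ell\le L$. Let $G:\mathbb R\to[-\infty,\infty)$ be a random function, with a maximizer $Z$. Suppose that, with overwhelming probability, $G$ is finite on $[-\ell,\ell]$, equals $-\infty$ outside $[-\ell-2,\ell+2]$, and is within a negligible $\eta>0$ of $\max_j|U_j|$ wherever it is finite. Then, uniformly in $k$, $\ell$ and $v$:*

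*(a) for each fixed bounded interval $I$, and each event $F$ with $\{G(Z)>v\}\subset F\subset\{G(Z)\ge v\}$,*
$$2\ell\,\mathbb P(Z\in I,\,F)=|I|\,\mathbb P(F)+o(1);$$

*(b) for each unit interval $I\subset[-\ell/2,\ell/2]$,*
$$\mathbb P(Z\in I,\ G(Z)\ge v)\le C\ell^{-1}\,\mathbb P(G(Z)>v)+n^{-\infty}.$$

*Proof.* All implications below hold on the overwhelming event. Let $I^+$ be the $\epsilon$-neighborhood of $I$, and $O=[-\ell,\ell]\setminus I^+$. If $Z\in I$ and $G(Z)\ge v$, then $V(I)\ge(V(O)\vee v)-2\eta$. By Lemma 9,
$$\mathbb P(Z\in I,\ G(Z)\ge v)\le(1+o(1))\,\mathbb P(\zeta_\ell\in I^+,\ V_\ell>v+2\eta)+n^{-\infty}.$$
Since $V_\ell>v+2\eta$ implies $G(Z)>v$, Lemma 10 gives (b). Letting $\epsilon\to0$, it also gives the upper bound in (a).

For the lower bound, let $I^-$ be $I$ shortened by $\epsilon$ at each end, and $O=[-\ell-2,\ell+2]\setminus I$. If $V(I^-)>(V(O)\vee v)+2\eta$, then $Z\in I$ and $G(Z)>v$. By Lemma 9,
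$$\mathbb P(Z\in I,\,F)\ge(1-o(1))\,\mathbb P(\zeta_{\ell+2}\in I^-,\ V_{\ell+2}>v-2\eta)-n^{-\infty}.$$
Since $F$ implies $V_{\ell+2}>v-2\eta$, Lemma 10(a) concludes the proof. $\square$

We use the theorem of Komlós, Major and Tusnády [KMT75] in the following form. For $N$ independent uniform variables $u_i$, there is, on an extended probability space, a Brownian bridge $\mathbb B$ such that, for all $y>0$ and with universal constants,
$$\mathbb P\Big(\sup_u\Big|\sum_{i\le N}(\mathbf 1_{u_i\le u}-u)-\sqrt N\,\mathbb B(u)\Big|>C\log N+y\Big)\le Ce^{-cy}.$$

**Lemma 12.** *Let $w_i\in[1,\log n]$ and $a_i$ be deterministic, with $W=\sum w_i\in[m,n]$, $|a_i|\le2\log^2n$ and $\sum a_i^2\ge cW$. Let the $u_i$ be i.i.d. uniform on $[0,1]$. There are a deterministic $\kappa\ge c'\sqrt W$, a negligible $\eta$ and an Ornstein–Uhlenbeck process $U$ with the following property. With overwhelming probability, for all $|z|\le\log(W/m)+2$ and $u=e^z/(1+e^z)$, we have $|U(z)|\le\log n$ and*
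$$\Big|\frac{\sum a_i(\mathbf 1_{u_i\le u}-u)}{\kappa\sqrt{u(1-u)}}-U(z)\Big|\le\eta,\qquad\Big|\sum w_i(\mathbf 1_{u_i\le u}-u)\Big|\le\eta\,Wu(1-u).$$

*Proof.* In this range, $Wu(1-u)\ge cm$. For deterministic coefficients $e_i\in[-1,1]$, Bernstein's inequality gives, with overwhelming probability and uniformly in $u$,
$$\Big|\sum e_i(\mathbf 1_{u_i\le u}-u)\Big|\le L^C\sqrt{Wu(1-u)}.\tag{13}$$
For the uniformity, apply it on a grid of mesh $1/n$, whose intervals each contain at most $\log^2 n$ points with overwhelming probability. This proves the bound on the weights.

Round each $a_i$ to a nearest multiple $\tilde a_i$ of $m^{-1/8}$, and set $\kappa^2=\sum\tilde a_i^2\ge cW/2$. By (13), rounding changes the normalized sum by at most $L^Cm^{-1/8}$.

The $\tilde a_i$ take at most $L^Cm^{1/8}$ values. Apply the Komlós–Major–Tusnády theorem independently to each group of equal values, with $y=\log^2n$. The weighted sum of the resulting bridges is $\kappa\mathbb B$, for a Brownian bridge $\mathbb B$. The total error is at most $L^Cm^{1/8}$, which is negligible compared with $\sqrt m$.

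Finally, $U(z)=\mathbb B(u)/\sqrt{u(1-u)}$ has covariance $e^{-|z-z'|/2}$. Its supremum over an interval of length $O(L)$ is at most $\log n$ in absolute value, with overwhelming probability. $\square$

The last two lemmas adapt standard arguments; compare [SBV15] and [KT24].

**Lemma 13.** *A tree $\hat g_1$ with minimal leaf size $m$ satisfies $\mathbb E\big(\hat g_1(X)-\mathbb E[g\mid\mathcal V(X)]\big)^2\to0$.*

*Proof.* Consider the functions $f$ that are constant on the leaves of a tree with grid thresholds and at most $n/m$ leaves, and whose values are multiples of $1/n$ bounded by $1+\log n$. There are $\exp(O(nL/m))$ of them.

Truncate $Y$ at $\log n$ and apply Hoeffding's inequality given the weights. With overwhelming probability, for all these functions,
$$\Big|\frac1n\sum_iw_i(Y_i-f(X_i))^2-\mathbb E(Y-f(X))^2\Big|\le L^Cm^{-1/2}.$$
By rounding, the bound extends to arbitrary leaf values bounded by $\log n$.

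The tree minimizes the weighted squared error among the functions that are constant on its leaves. Its population error therefore exceeds that of $\bar g=\mathbb E[g\mid\mathcal V(\cdot)]$ by a negligible amount. This excess equals $\int(\hat g_1-\bar g)^2d\mu$. The exceptional event has probability $O(n^{-8})$, and it contributes $o(1)$ because $|\hat g_1|\le\max_i|Y_i|$. $\square$

A cell $A$ is *$\eta$-faithful* if every column has an admissible split, every split with $\Delta>\eta$ is admissible, and $|\Gamma/W(A)-\Delta|\le\eta$ for all admissible splits.

**Lemma 14.** *Let $\epsilon,\delta$ be as in (G), let $\eta\le\delta/4$, and suppose that the tree may grow to depth $D$. Then*
$$\mathbb E\operatorname{Var}(g\mid\mathcal V(X))\le\epsilon+\|g\|_\infty^2\Big(\frac{2d\operatorname{Var}g(X)}{\delta qD}+\mathbb P(\text{some }A_t,\ t<D,\text{ is not }\eta\text{-faithful})\Big).$$

*Proof.* The sequence $\mathbb E\operatorname{Var}(g\mid A_t)$ decreases at each step by the expected population gain of the split. These expected gains therefore sum to at most $\operatorname{Var}g(X)$.

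Let $E_t$ be the event that $A_0,\dots,A_t$ are faithful and $\operatorname{Var}(g\mid A_t)\ge\epsilon$. On $E_t$, some column has an admissible split with $\Delta\ge\delta$. This column is offered with conditional probability $q/d$. In that case, the chosen split has $\Delta\ge\delta-2\eta\ge\delta/2$. Hence
$$\sum_{t<D}\mathbb P(E_t)\le\frac{2d\operatorname{Var}g(X)}{\delta q}.$$
Choose $t<D$ that minimizes $\mathbb P(E_t)$, and use $\mathbb E\operatorname{Var}(g\mid\mathcal V(X))\le\mathbb E\operatorname{Var}(g\mid A_t)$. $\square$
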